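\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmAlph}{Theorem}
\renewcommand{\thethmAlph}{\Alph{thmAlph}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\AG}{A_\Gamma}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcG}{\mathcal{G}}
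\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcP}{\mathcal{P}}

\title{From Borel--Serre to Bestvina--Feighn:\\ Duality for Out(RAAGs)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all finite graphs $\Gamma$ for which $\Out(\AG)$ is a virtual duality group. This is the case exactly when, for every subgraph $K$, the vertices $v$ such that $K$ is a component of $\Gamma\setminus\st(v)$ span a Cohen--Macaulay flag complex. We also give closed formulas for the virtual cohomological dimension of $\Out(\AG)$ and for its homological connectivity at infinity. The main ingredient is an extension of the duality theorem of Bestvina--Feighn to automorphism groups of free products. It also implies that the stabiliser in $\Out(F_n)$ of any finite set of conjugacy classes is a virtual duality group.
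\end{abstract}

\section{Introduction}
The right-angled Artin group (RAAG) $\AG$ of a finite simplicial graph $\Gamma$ has one generator for each vertex, and two generators commute if they span an edge. The groups $\Out(\AG)$ include $\GL_n(\Z)$ and $\Out(F_n)$. These two are \emph{virtual duality groups} in the sense of Bieri--Eckmann \cite{BE}: their cohomology with group ring coefficients is torsion-free and concentrated in a single degree. For $\GL_n(\Z)$, Borel and Serre \cite{BS} deduced this from the sphericity of the Tits building. For $\Out(F_n)$, it is a theorem of Bestvina and Feighn \cite{BF}.

It is natural to ask how much of this survives for general $\Gamma$. Br\"uck \cite{Br} constructed a Cohen--Macaulay complex for $\Out(\AG)$ that generalises the Tits building, and asked whether it plays a role at infinity as the building does. Vogtmann \cite{Vo} asked whether $\Out(\AG)$ is always a virtual duality group. Wade and Br\"uck \cite{Wa} found counterexamples, and more come from Wiedmer's theorem that every RAAG has finite index in some $\Out(\AG)$ \cite{Wi}. This left open the question for which graphs duality holds. In this article, we answer it.

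We identify sets of vertices with the subgraphs they span. For $K\subseteq\Gamma$, let
\[
M(K)=\{v\in\Gamma \mid K \text{ is a connected component of }\Gamma\setminus\st(v)\}.
\]
These are the vertices by which $K$ can be partially conjugated as one indivisible piece. We call a graph \emph{Cohen--Macaulay} if it is empty or its flag complex is Cohen--Macaulay over $\Z$.

\begin{thmAlph}\label{thmA}
The group $\Out(\AG)$ is a virtual duality group if and only if $M(K)$ is Cohen--Macaulay for every $K\subseteq\Gamma$.
\end{thmAlph}

This should be compared with the theorem of Brady and Meier \cite{BM} that $\AG$ is a duality group if and only if $\Gamma$ is Cohen--Macaulay.

We can also say exactly how far duality fails. Fix a field $\F$. For a group $G$, let $\dep G$ and $\dim G$ be the smallest and the largest $j$ with $H^j(G;\F G)\neq0$. The first number measures homological connectivity at infinity. For the groups $\Out(\AG)$, the second is the virtual cohomological dimension. For a graph $X$, we write $\dep X$ and $\dim X$ for the values on $A_X$. Both are known (see Section~\ref{sec:raags}); $\dim X$ is the size of a largest clique.

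For $\Theta\subseteq\Gamma$, let $\lk(\Theta)$ be the set of vertices adjacent to all of $\Theta$, so $\lk(\emptyset)=\Gamma$. Let $N(\Theta)$ be the set of vertices outside $\Theta$ that have a neighbour in $\Theta$. A non-empty set of the form $M=\lk(\Theta)$ is called \emph{closed}. The components of $\Gamma\setminus\lk(M)$ cut $M$ into \emph{parts}. A part is \emph{loose} if the component containing it is a single vertex. If $M$ has $m$ loose parts and the other parts are $X_1,\dots,X_k$, we define for $f\in\{\dep,\dim\}$
\begin{equation}\label{eq:e}
e_f(M)=(2m+k-2)f(M)+\sum_{i=1}^k f(X_i)+
\begin{cases}
-1 & \text{if } k=0,\\
\dep X_1-1&\text{if } k=1,\ m\geq1,\ f=\dep,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Let $p(M)$ be the number of components $K$ of $\Gamma\setminus\lk(M)$ that are disjoint from $M$ and satisfy $\lk(N(K))=M$. Let $z(\Gamma)$ be the number of vertices with $\st(v)=\Gamma$. Finally, let $t(\Gamma)$ be the number of unordered pairs of distinct vertices such that the star of one contains the star of the other.

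\begin{thmAlph}\label{thmB}
For every finite graph $\Gamma$, every field and $f\in\{\dep,\dim\}$,
\[
f(\Out(\AG))=t(\Gamma)+z(\Gamma)+\sum_{M\text{ closed}}\bigl(e_f(M)+p(M)f(M)\bigr).
\]
For $f=\dim$, this number is $\vcd(\Out(\AG))$.
\end{thmAlph}

Day, Sale and Wade \cite{DSW} gave a recursive algorithm that computes the virtual cohomological dimension. As far as we know, closed formulas were available only for special families such as trees \cite{BCV}, and there was no general method to compute $\dep\Out(\AG)$.

\paragraph{Some consequences}
\begin{itemize}
\item \emph{Dimension two.} If $\Gamma$ is connected and has no triangles, then $\Out(\AG)$ is a virtual duality group (Section~\ref{sec:examples}).
\item \emph{A smallest counterexample.} Duality holds for all graphs with at most three vertices and fails for $\Out(\Z^2\ast F_2)$ (Section~\ref{sec:examples}).
\item \emph{Relative automorphism groups.} Theorem~\ref{thmA} extends to all relative automorphism groups of RAAGs, which include the parabolic subgroups of \cite{Br} (Theorem~\ref{thm:relative}).
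\end{itemize}

Like \cite{Br}, \cite{DSW} and \cite{Wa}, we use the decomposition of $\Out(\AG)$ due to Day and Wade \cite{DW}. Its pieces are free abelian groups, general linear groups and \emph{Fouxe-Rabinovitch groups} $\Out(G;\{G_i\}^t)$. The latter consist of the outer automorphisms of a free product that act on each factor $G_i$ as a conjugation. They were the obstacle to a classification. Apart from a few small cases, the only ones whose duality we have seen settled are $\Out(F_n)$ and the pure symmetric automorphism groups of free groups \cite{BMMM}. We treat all of them.

\begin{thmAlph}\label{thmC}
Let $G=G_1\ast\dots\ast G_k\ast F_m$ with $k\geq1$ and $2m+k\geq2$. Assume that each $G_i$ is non-trivial and that $G_i$ and $\bar G_i=G_i/Z(G_i)$ are of type F. Then $\mcO=\Out(G;\{G_i\}^t)$ satisfies
\begin{align*}
\dim\mcO&=(2m+k-2)\max_i\dim G_i+\sum_i\dim\bar G_i,\\
\dep\mcO&=2m+k-2+\sum_i\dep\bar G_i+\begin{cases}\dep G_1-1&\text{if }k=1,\\0&\text{if }k\geq2.\end{cases}
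\end{align*}
In particular, $\mcO$ is a virtual duality group over $\F$ if and only if one of the following holds:
\begin{enumerate}
\item all $G_i$ are free;
\item $(k,m)=(2,0)$, and $\bar G_1$ and $\bar G_2$ are duality groups over $\F$;
\item $(k,m)=(1,1)$, and $G_1$ and $\bar G_1$ are duality groups over $\F$.
\end{enumerate}
\end{thmAlph}

The dimension was computed in \cite{DSW}; the formula for $\dep\mcO$ is the new part. It has applications outside the setting of RAAGs.

\begin{thmAlph}\label{thmD}
\leavevmode
\begin{enumerate}
\item For every finite family $\mcH$ of finitely generated subgroups of $F_n$, the McCool group $\Out(F_n;\mcH^t)$ is a virtual duality group. In particular, so is the stabiliser of any finite set of conjugacy classes.
\item Let $G$ be a torsion-free hyperbolic group. Then $\Out(G)$ is a virtual duality group over $\F$ if and only if $G$ is free, one-ended, or of the form $G_1\ast G_2$ or $G_1\ast\Z$ with $G_i$ one-ended duality groups over $\F$.
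\end{enumerate}
\end{thmAlph}

To prove Theorem~\ref{thmC}, we stratify relative Outer space by stabiliser type, in the spirit of \cite{BMMM}. The strata are products of complexes of graphs with leaves. We show that each has compactly supported cohomology in at most one degree. For this, we order the vertices by a length function as in Culler--Vogtmann \cite{CV} and \cite{BF}. Our local analysis is modelled on that of Bux, Savchuk and Vogtmann \cite{BSV}; the convexity of the Lov\'asz extension \cite{Lo} makes it short.

\paragraph{Structure of the article}
Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:leaves} studies graphs with leaves, and Section~\ref{sec:FR} deduces Theorems~\ref{thmC} and~\ref{thmD}; these two sections do not involve RAAGs. In Section~\ref{sec:relative}, we follow the sets $M(K)$ through the decomposition of Day--Wade. Theorems~\ref{thmA} and~\ref{thmB} are proved in Section~\ref{sec:main}. Section~\ref{sec:examples} contains examples and Section~\ref{sec:closing} open questions.

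\section{Preliminaries}\label{sec:prelim}

\subsection{Cohomology with group ring coefficients}
Throughout, cohomology is taken with coefficients in a fixed field $\F$. The numbers $\dep G$ and $\dim G$ do not change when passing to a subgroup of finite index, and $\dep G\geq1$ if $G$ is infinite. A group of type VF is a \emph{virtual duality group over $\F$} if $\dep G=\dim G$. It is a virtual duality group if and only if, for every field, these numbers agree and their common value does not depend on the field. Its virtual cohomological dimension is the maximum of $\dim G$ over all fields. See \cite{Bi} for these facts and for the following lemma.

\begin{lemma}\label{lem:extension}
Let $1\to N\to G\to Q\to1$ be exact, with $N$ and $Q$ of type VF. Then $f(G)=f(N)+f(Q)$ for $f\in\{\dep,\dim\}$. In particular, $\dep G=\dim G$ if and only if this holds for both $N$ and $Q$.
\end{lemma}
\begin{proof}
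The $Q$-module $H^q(N;\F G)$ is induced from the trivial group. Hence, the Lyndon--Hochschild--Serre spectral sequence has $E_2^{pq}=H^p(Q;\F Q)\otimes H^q(N;\F N)$. Its two extreme corners survive.
\end{proof}

\subsection{RAAGs and the Cohen--Macaulay property}\label{sec:raags}
Let $X$ be a graph. By \cite{BM,JM}, $\dim X$ is the size of a largest clique and
\[
\dep X=\min\{|\sigma|+j+1\mid \tilde H^j(\lk\sigma)\neq0\}.
\]
Here $\sigma$ runs over the cliques of $X$, including the empty one, and links are taken in the flag complex. Thus $\dep X=\dim X$ if and only if $X$ is Cohen--Macaulay over $\F$.

Both invariants are $0$ on the empty graph, $1$ on a point, and additive under joins. The \emph{join factors} of $X$ are the components of its complement graph, and $X$ is Cohen--Macaulay if and only if all of them are. If $X$ is disconnected, it has only one join factor and $\dep X=1$, so it is Cohen--Macaulay if and only if it has no edges. Finally, $f(A_X/Z(A_X))=f(X)-z(X)$.

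\subsection{Submodular functions}
A real function $h$ on the subsets of a set is \emph{submodular} if $h(X)+h(X')\geq h(X\cap X')+h(X\cup X')$ for all $X,X'$.

\begin{lemma}\label{lem:convex}
Let $Y$ be a finite non-empty set and $\Sigma\cong S^{|Y|-2}$ the order complex of its non-empty proper subsets. Let $h$ be submodular, with $h(\emptyset)=h(Y)=0$ and $h(X)\neq0$ for all other $X$. Then the full subcomplex $\Sigma_+$ on the vertices with $h>0$ is either equal to $\Sigma$ or acyclic.
\end{lemma}
\begin{proof}
Sending $X$ to its indicator vector identifies $\Sigma$ with the sphere of rays in $\mathbb R^Y/\mathbb R(1,\dots,1)$. Extend $h$ linearly over the cone on each simplex. The resulting function is convex \cite{Lo}. If $\Sigma_+\neq\Sigma$, the set where it is negative is therefore a non-empty open convex cone, so it is contractible. By linearity, this set is homotopy equivalent to the full subcomplex on the vertices with $h<0$. The claim follows from Alexander duality.
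\end{proof}

\section{Graphs with leaves}\label{sec:leaves}

\paragraph{Standing assumptions}
Let $F$ be a free group of rank $g$ and $\Omega$ a free $F$-set with $s\geq1$ orbits, where $2g+s\geq2$.

\medskip
An \emph{$\Omega$-tree} is a simplicial tree $T$ without vertices of valence two, together with a free cocompact $F$-action and an equivariant identification of its set of leaves with $\Omega$. We consider these up to isomorphism, and write $E(T)$ for the set of edge orbits. A subset $\Phi\subseteq E(T)$ is \emph{admissible} if it is a forest in $T/F$ none of whose components contains two leaves. Define a chain complex with one generator $(T,\Phi)$ of degree $|\Phi|$ for each admissible $\Phi$, and with
\[
\partial(T,\Phi)=\sum_{e\in\Phi}\pm(T,\Phi\setminus e)\;-\sum_{\substack{e\in\Phi\\ e\text{ not incident to a leaf}}}\pm(T/e,\Phi\setminus e).
\]
The signs are those of a cube with edge directions $\Phi$. Each generator is a face of finitely many others, so the finitely supported cochains form a complex $C(F,\Omega)$. The aim of this section is to show:

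\begin{proposition}\label{prop:leaves}
The cohomology of $C(F,\Omega)$ is concentrated in degree $2g+s-2$. It is non-zero if and only if $s\geq2$.
\end{proposition}

\subsection{Weights}
Choose a positive, symmetric, $F$-invariant function $\varepsilon$ on pairs of distinct points of $\Omega$, and set
\[
c(U)=\sum_{x\in U,\ y\notin U}\varepsilon(x,y)\qquad\text{for }U\subseteq\Omega .
\]
This function is submodular and invariant under complements. An edge $e$ of an $\Omega$-tree, or of a collapse $T/\Phi$, cuts $\Omega$ into two sets $U$ and $\Omega\setminus U$. Its \emph{weight} is $w(e)=c(U)$. The total weight of such a tree is
\begin{equation}\label{eq:weight}
w(T)=\sum_{e\in E(T)}w(e)=\sum_{\{x,y\}\bmod F}\varepsilon(x,y)\,d_T(x,y).
\end{equation}
All these trees induce bi-Lipschitz equivalent metrics on $\Omega$, so all weights are finite if $\varepsilon$ decays fast enough.

The edge lengths of a metric $\Omega$-tree are determined by the distances between its leaves. Hence, the functionals $\varepsilon\mapsto w(e)$ for $e\in E(T)$ are linearly independent. There are only countably many $T$. Choosing the values of $\varepsilon$ independently at random in small intervals, we can therefore assume that \emph{different edge orbits of one tree have different weights.}

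A tree $R=T/\Phi$ with $\Phi$ a maximal admissible set is called \emph{reduced}. Its vertex set is $\Omega$, and it has $g+s-1$ edge orbits.

\begin{lemma}\label{lem:finite}
For every $b$, there are only finitely many reduced trees with $w(R)\leq b$.
\end{lemma}
\begin{proof}
Fix a reduced tree $R_0$. By \eqref{eq:weight}, the endpoints of each edge of $R_0$ have bounded distance in $R$. The tree $R$ is determined by the graph $R/F$, whose vertex set is $\Omega/F$, together with the edge paths in it that correspond to the edges of $R_0/F$. There are finitely many possibilities for these.
\end{proof}

\subsection{Complexes of heavy partitions}
Fix a reduced tree $R$ and a vertex $x\in\Omega$. Let $H=H_x$ be the set of edges of $R$ at $x$ and put $\hat H=H\sqcup\{*\}$. Every $h\in H$ leads to a branch of $R$ with vertex set $\Omega_h$. Setting $\Omega_*=\{x\}$, we obtain a partition of $\Omega$. For $U\subseteq\hat H$, write $c(U)=c(\bigcup_{u\in U}\Omega_u)$.

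If $A\subseteq H$ has at least two elements, we can \emph{blow up} $A$: equivariantly move the edges in $A$ to a new vertex and join this vertex to $x$. The new edge has weight $c(A)$. In particular, $c(A)\neq w(e)$ for all $e\in E(R)$.

An edge $e$ of $R/F$ at the image of $x$ determines a pair of elements of $\hat H$. If $e$ is a loop, the pair consists of its two ends. Otherwise, it consists of its end at $x$ and of $*$. We say that $U\subseteq\hat H$ \emph{splits} $e$ if it contains exactly one element of this pair.

\begin{definition}
A set $U\subseteq\hat H$ is \emph{heavy} if it splits some $e$ with $w(e)\leq c(U)$. Otherwise, it is \emph{light}.
\end{definition}

This only depends on the partition $\{U,\hat H\setminus U\}$. Every singleton in $H$ is heavy.

Let $\mcP$ be a partition of $\hat H$ into $q\geq3$ heavy sets, which we call \emph{cells}. Let $\mcK(\mcP)$ be the following flag complex. Its vertices are the heavy partitions of $\hat H$ into two sides that are both unions of at least two cells. Two vertices are adjacent if a side of one is contained in a side of the other. This complex has dimension at most $q-4$.

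\begin{lemma}\label{lem:heavy}
The reduced cohomology of $\mcK(\mcP)$ is concentrated in degree $q-4$. It is non-zero if every subset of $\hat H$ that splits an edge is heavy.
\end{lemma}
\begin{proof}
Let $e$ be the edge of least weight that is split by some cell. Put $\theta=w(e)$ and let $U,U'$ be the two cells that split $e$. Every edge split by a union of cells has weight at least $\theta$. As $U$ and $U'$ are heavy, this gives $c(U),c(U')\geq\theta$. It also shows that a union of cells separating $U$ from $U'$ is heavy if and only if $c\geq\theta$ on it.

Let $\mcK_0$ be the full subcomplex on the vertices that separate $U$ from $U'$, and let $Y=\mcP\setminus\{U,U'\}$. Define $h(X)=c(U\cup\bigcup X)-\theta$ for non-empty proper subsets $X\subset Y$, and $h(\emptyset)=h(Y)=0$. The same formula would give the non-negative values $c(U)-\theta$ and $c(U')-\theta$ at $\emptyset$ and $Y$. Lowering these two values preserves submodularity, so $h$ is submodular. By Lemma~\ref{lem:convex}, $\mcK_0$ is a $(q-4)$-sphere or acyclic. Under the hypothesis of the second claim, it is a sphere, which proves that claim.

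Every other vertex is given by a heavy union $B$ of at least two cells from $Y$. Let $\mcB$ be a set of such unions which, with each $B$, contains all such unions inside $B$. Let $\mcK(\mcP,\mcB)$ be the full subcomplex on $\mcK_0$ and $\mcB$. We show that its reduced cohomology is concentrated in degree $q-4$, by induction on $q$ and then on $|\mcB|$. The case $\mcB=\emptyset$ has just been treated.

Let $B\in\mcB$ be maximal, consisting of $b$ cells. Let $\mcP_{\rm in}$ be obtained from $\mcP$ by merging the cells outside $B$, and $\mcP_{\rm out}$ by merging those inside $B$. These are partitions into $b+1$ and $q-b+1$ heavy sets, and both numbers lie between $3$ and $q-1$. The data $e,U,U'$ for $\mcP_{\rm out}$ are the same as for $\mcP$. The link of $B$ in $\mcK(\mcP,\mcB)$ is the join
\[
\mcK(\mcP_{\rm in})\ast\mcK\bigl(\mcP_{\rm out},\{B'\in\mcB\mid B'\cap B=\emptyset\}\bigr).
\]
By induction, its reduced cohomology is concentrated in degree $(b-3)+(q-b-3)+1=q-5$. The complex $\mcK(\mcP,\mcB)$ is obtained from $\mcK(\mcP,\mcB\setminus\{B\})$ by coning off this link, and the claim follows.
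\end{proof}

\subsection{Proof of Proposition~\ref{prop:leaves}}
Let $(T,\Phi)$ be a generator. The reduced collapses of $T/\Phi$ correspond to the spanning trees of the finite graph obtained from $(T/\Phi)/F$ by identifying all vertices in $\Omega/F$. Since edge weights are distinct, there is a unique spanning tree of least weight. It is characterised by the property that every edge outside of it is heavier than all other edges of its fundamental cycle. Let $\rho(T,\Phi)$ be the corresponding reduced tree. It is the unique reduced collapse of $T/\Phi$ of largest weight.

The coboundary of $(T,\Phi)$ involves generators of two kinds. Those of the form $(T',\Phi\cup e)$ with $T'/e=T$ have the same $\rho$. Those of the form $(T,\Phi\cup e)$ have the same $\rho$ or a strictly lighter one. Hence, the weight of $\rho$ defines an increasing filtration of $C(F,\Omega)$. By Lemma~\ref{lem:finite}, it is a filtration by finite-dimensional subcomplexes. The graded pieces are direct sums of complexes $C_R$, spanned by the generators with $\rho=R$.

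Fix $R$ and representatives $x$ of $\Omega/F$. An $\Omega$-tree collapsing to $R$ is obtained by blowing up a family $\mcN=\bigsqcup_x\mcN_x$. Here, $\mcN_x$ is a set of subsets of $H_x$, each of size at least two, any two of which are nested or disjoint. As $x$ has to become a leaf, $H_x\in\mcN_x$ whenever $|H_x|\geq2$. The new edge given by $A\in\mcN$ lies on the fundamental cycle of $e\in E(R)$ if and only if $A$ splits $e$. So $C_R$ is spanned by the pairs $(\mcN,\Phi)$ with $\Phi\subseteq\mcN$ such that every member of $\mcN\setminus\Phi$ is light. Its differential either adds a member of $\mcN$ to $\Phi$ or adds a new set to both $\mcN$ and $\Phi$.

Filter $C_R$ by $|\mcN|$. The part belonging to a fixed $\mcN$ is acyclic unless all members of $\mcN$ are heavy, and in that case it has the single generator $(\mcN,\mcN)$. Thus, $C_R$ is acyclic if some $H_x$ with $|H_x|\geq 2$ is light. Otherwise, for each $x$ with $|H_x|\geq2$, the partition $\mcP_x$ of $\hat H_x$ into singletons consists of heavy sets. Then $H^*(C_R)$ is the tensor product of the reduced cohomology groups of these $\mcK(\mcP_x)$. By Lemma~\ref{lem:heavy}, only families with $|\mcN_x|=|H_x|-1$ contribute, so $H^*(C_R)$ is concentrated in degree
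\[
\sum_x(|H_x|-1)=2(g+s-1)-s=2g+s-2.
\]
It follows that the cohomology of $C(F,\Omega)$ is concentrated in this degree, and that it is non-zero as soon as some $H^*(C_R)$ is.

If $s=1$, then $H_x$ splits no edge and is light, so every $C_R$ is acyclic. Let $s\geq2$ and choose $R$ of least weight. If $A\subseteq H_x$ splits $e$ and $c(A)<w(e)$, then blowing up $A$ and collapsing $e$ gives a lighter reduced tree, which is impossible. So every set that splits an edge is heavy. This applies to each $H_x$, because every vertex of $R/F$ meets an edge that is not a loop. By Lemma~\ref{lem:heavy}, $H^*(C_R)\neq0$. \qed

\section{The base cases: Fouxe-Rabinovitch groups}\label{sec:FR}

\paragraph{Standing assumptions}
Let $G$ and $\mcO$ be as in Theorem~\ref{thmC}. We write $a_i=\dep G_i$ and $b_i=\dim G_i$, and $\bar a_i$ and $\bar b_i$ for the values on $\bar G_i$. Note that $a_i\geq1$.

\subsection{Relative Outer space}
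Consider the minimal simplicial $G$-trees $T$ with trivial edge stabilisers whose non-trivial vertex stabilisers are exactly the conjugates of the $G_i$. Vertices with non-trivial stabiliser are \emph{special}; all others are required to have valence at least three. Let $v_i(T)$ be the valence of the $i$-th special vertex of $T/G$.

These trees are the vertices of the spine $L$ of relative Outer space. This is a cube complex. It has one cube $(T,\Phi)$ for each forest $\Phi\subseteq T/G$ none of whose components contains two special vertices, and the faces of this cube are $(T,\Phi\setminus e)$ and $(T/e,\Phi\setminus e)$ for $e\in\Phi$.

By Guirardel--Levitt \cite{GL1,GL2}, $L$ is contractible and $\mcO$ acts cocompactly on it. Let $\mcO^0$ be the finite index subgroup that acts trivially on $H_1(G/\langle\langle G_1,\dots,G_k\rangle\rangle;\Z/3)$. An element of $\mcO^0$ that fixes $T$ acts trivially on $T/G$. Hence, the stabiliser of $(T,\Phi)$ in $\mcO^0$ fixes this cube pointwise, and it is the group of twists around the edges at special vertices,
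\[
\Tw(T)\cong\prod_i G_i^{v_i(T)}/Z(G_i),
\]
with $Z(G_i)$ embedded diagonally; see \cite{Le,GL1} and also \cite{DSW}. This group is an extension of $\prod\bar G_i$ by $\prod G_i^{v_i-1}$. So it is of type F, and therefore so is $\mcO^0$. By Lemma~\ref{lem:extension},
\begin{equation}\label{eq:twists}
\dep\Tw(T)=\sum_i\bigl((v_i-1)a_i+\bar a_i\bigr),\qquad
\dim\Tw(T)=\sum_i\bigl((v_i-1)b_i+\bar b_i\bigr).
\end{equation}

\subsection{Proof of Theorem~\ref{thmC}}
Let $L_n$ be the union of the cubes $(T,\Phi)$ with $\sum_iv_i(T)\geq n$. Collapsing edges does not decrease valences, so this is a subcomplex. The filtration gives a spectral sequence converging to $H^*(\mcO^0;\F\mcO^0)$, whose first page consists of the groups
\[
E(n)=H^*_{\mcO^0}(L_n,L_{n+1};\F\mcO^0).
\]
Its differentials raise the degree by one and go from larger to smaller $n$.

\paragraph{The strata}
Cut $T$ open at its special vertices. Each resulting \emph{piece} $P$ has a free stabiliser $F_P$, of rank $g_P$ say. It is an $\Omega_P$-tree, where $\Omega_P$ is its set of leaves; let $s_P$ be the number of orbits in $\Omega_P$. Replacing each piece by the cone on its leaves gives a bipartite $G$-tree $S$, the \emph{type} of $T$. The valences $v_i$ and the group $\Tw(T)=\Tw(S)$ only depend on $S$. Conversely, a tree of type $S$ is the same as a choice of one $\Omega_P$-tree for each orbit of pieces. A cube on it is a choice of an admissible set in each of them.

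A face of $(T,\Phi)$ has the same type as $T$ unless it is obtained by collapsing an edge at a special vertex, and then it has larger total valence. Hence, the finitely supported cochains on the cubes of type $S$ form the complex
\[
C_S=\bigotimes_{P\bmod G}C(F_P,\Omega_P).
\]
We have $\sum_Ps_P=\sum_iv_i$, and the Euler characteristic of $T/G$ is $1-m=k+\sum_P(1-g_P)-\sum_Ps_P$. By Proposition~\ref{prop:leaves}, $H^*(C_S)$ is therefore concentrated in degree
\begin{equation}\label{eq:degree}
\sum_P(2g_P+s_P-2)=2m+2k-2-\sum_iv_i .
\end{equation}
It is non-zero if and only if $s_P\geq2$ for all $P$.

We compute $E(n)$ by filtering by the dimension of cubes. The stabiliser $H$ of a cube is of type F, so $H^q(H;\F\mcO^0)$ is the direct sum of the groups $H^q(H';\F H')$, with one summand for each cube in the orbit and $H'$ its stabiliser. Stabilisers are constant on each type, so the first differential is the coboundary of the complexes $C_S$. The second page is concentrated in the column \eqref{eq:degree}, and we obtain
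\[
E(n)\cong\bigoplus_{S:\ \sum v_i=n}H^*(C_S)\otimes H^*(\Tw(S);\F\Tw(S)).
\]
By \eqref{eq:twists} and \eqref{eq:degree}, the lowest and highest degrees of a non-zero summand are
\begin{align*}
\alpha(S)&=2m+k-2+\sum_i\bar a_i+\sum_i(v_i-1)(a_i-1),\\
\beta(S)&=2m+k-2+\sum_i\bar b_i+\sum_i(v_i-1)(b_i-1).
\end{align*}

\paragraph{The lowest degree}
Let $k\geq2$. The smallest possible $n$ is $k$, where all $v_i=1$. There is a type with these valences that has a single orbit of pieces, with $(g_P,s_P)=(m,k)$. It contributes non-trivially and minimises $\alpha$.

Let $k=1$. Then $v_1=1$ forces $s_P=1$, so $E(1)=0$. There is a type with $v_1=2$ that has a single orbit of pieces, with $(g_P,s_P)=(m-1,2)$. It contributes non-trivially and minimises $\alpha$ among the contributing types.

In both cases, the lowest degree of the first page occurs in the non-zero $E(n)$ with smallest $n$. A class there supports no differential. It cannot be hit either, as there is nothing in lower degree. This gives the formula for $\dep\mcO$.

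\paragraph{The highest degree}
As \eqref{eq:degree} is non-negative, $\sum_i(v_i-1)\leq2m+k-2$. Choose $j$ with $b_j$ maximal. Take $T$ such that $T/G$ consists of $m$ loops at the $j$-th special vertex and one edge from this vertex to each of the other special vertices. All its pieces are single edges, so it contributes non-trivially. It maximises both $\beta$ and $n$. A class of degree $\beta$ in this $E(n)$ can neither be hit nor support a differential. This gives the formula for $\dim\mcO$.

\paragraph{Duality}
With $b=\max_ib_i$, we get
\[
\dim\mcO-\dep\mcO=\sum_i(\bar b_i-\bar a_i)+
\begin{cases}
(2m+k-2)(b-1)&\text{if }k\geq2,\\
(2m-2)(b-1)+(b_1-a_1)&\text{if }k=1.
\end{cases}
\]
All summands are non-negative. The coefficient of $b-1$ is positive unless $(k,m)$ is $(2,0)$ or $(1,1)$. A group of type F with $\dim=1$ is free, by the theorem of Stallings and Dunwoody. If all $G_i$ are free, every summand vanishes. The criterion follows. \qed

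\subsection{Proof of Theorem~\ref{thmD}}
Let $G$ be torsion-free hyperbolic and $\mcH$ a finite family of finitely generated subgroups. Let $G=G_1\ast\dots\ast G_k\ast F_m$ be the Grushko decomposition relative to $\mcH$, and let $\mcH_i$ consist of the members of $\mcH$ conjugated into $G_i$. The subgroup of $\Out(G;\mcH^t)$ that preserves each conjugacy class $[G_i]$ has finite index. It is an extension of $\prod_i\Out(G_i;\mcH_i^t)$ by $\Out(G;\{G_i\}^t)$.

By Guirardel--Levitt \cite{GL3}, each $\Out(G_i;\mcH_i^t)$ is virtually an extension of a product of mapping class groups of compact surfaces by a finitely generated free abelian group. By Harer \cite{Ha}, Ivanov \cite{Iv} and Lemma~\ref{lem:extension}, it is thus a virtual duality group. So it only remains to consider $\Out(G;\{G_i\}^t)$.

This group is trivial if $(k,m)=(1,0)$, and \cite{BF} applies if $k=0$. In the other cases we use Theorem~\ref{thmC}. If $G$ is free, then so are all $G_i$, and we get duality with a dimension that does not depend on the field. If $\mcH=\emptyset$, the $G_i$ are one-ended and have trivial centre, so duality holds exactly in the cases listed. \qed

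\section{Relative automorphism groups of RAAGs}\label{sec:relative}

\subsection{The decomposition of Day--Wade}
We use the notation of \cite[Section~5]{Br}. If $\lk(x)\subseteq\st(v)$ and $x\neq v$, the \emph{transvection} $\rho_x^v$ sends $x$ to $xv$. If $K$ is a union of components of $\Gamma\setminus\st(v)$, the \emph{partial conjugation} $\pi_K^v$ conjugates $K$ by $v$. Together with the inversions, these generate a finite index subgroup $\Out^0(\AG)$ of $\Out(\AG)$.

For families $\mcG,\mcH$ of subgroups of the form $A_\Delta$, the \emph{relative automorphism group} $\Out^0(\AG;\mcG,\mcH^t)$ consists of the elements of $\Out^0(\AG)$ that preserve each member of $\mcG$ up to conjugacy and act on each member of $\mcH$ as a conjugation.

\paragraph{Standing assumptions}
Let $O$ be a relative automorphism group of $\AG$. A proper subgraph $\Delta\subset\Gamma$ is \emph{invariant} if $O$ preserves $A_\Delta$ up to conjugacy.

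\medskip
For $v\in\Gamma$, consider the equivalence relation on $\Gamma\setminus\st(v)$ generated by declaring two vertices equivalent if they are adjacent, or if they lie in a common invariant subgraph that does not contain $v$. Its classes are the \emph{blocks at $v$}. We need the following results.

\begin{theorem}[{Day--Wade \cite[Sections~3--5]{DW}; see also \cite[Section~5]{Br}}]\label{thm:DW}
\leavevmode
\begin{enumerate}
\item The group $O$ is of type VF and is generated by the inversions, transvections and partial conjugations in it. We have $\pi_K^v\in O$ if and only if $K$ is a union of blocks at $v$. If $\rho_x^v\in O$, every invariant subgraph containing $x$ contains $v$. The set $\{x\}\cup\{v\mid\rho_x^v\in O\}$ is invariant or equal to $\Gamma$.
\item Let $\Delta$ be invariant and $R\colon O\to\Out(A_\Delta)$ the restriction map. Then $\ker R$ and $\im R$ are relative automorphism groups.
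\begin{itemize}
\item A transvection $\rho_x^v\in O$ lies in $\ker R$ if and only if $x\notin\Delta$. The others restrict to the transvections of $\im R$.
\item A partial conjugation $\pi_K^v\in O$ lies in $\ker R$ if and only if $K\cap\Delta=\emptyset$ or $\Delta\setminus\st(v)\subseteq K$. The partial conjugations in $\im R$ are the $\pi^v_{K\cap\Delta}$ with $v\in\Delta$ and $\pi_K^v\in O$.
\end{itemize}
\item If all restriction maps of $O$ are trivial, one of the following holds.
\begin{enumerate}
\item[(a)] $\Gamma$ is complete and $O\cong\Z^{ln}\rtimes\GL_n(\Z)$ is the group of all automorphisms fixing $l=|\Gamma|-n$ of the generators.
\item[(b)] $\Gamma$ is not complete and the set $Z$ of vertices with $\st(v)=\Gamma$ is non-empty. Killing $Z$ maps $O$ onto a relative automorphism group $O'$ of $A_{\Gamma\setminus Z}$, which has the same transvections and partial conjugations within $\Gamma\setminus Z$. The kernel is free abelian on the transvections $\rho_x^v\in O$ with $v\in Z$.
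\item[(c)] $\Gamma$ is the disjoint union of at least two \emph{parts}, namely subgraphs $X_1,\dots,X_k$ and $m$ isolated vertices, which we call \emph{loose}. We have $O=\Out(\AG;\{A_{X_i}\}^t)$.
\item[(d)] $O$ is free abelian, $z(\Gamma)=0$, and $\Gamma$ is not a disjoint union of two non-empty subgraphs such that every edge and every invariant subgraph lies in one of them.
\end{enumerate}
\end{enumerate}
\end{theorem}

This allows induction on the number of vertices of $\Gamma$ and then on the number of inversions, transvections and partial conjugations in $O$. The base cases are (a), (c) and (d).

\subsection{Clusters}
For $K\subseteq\Gamma$ and $x\in\Gamma$, define
\[
M_O(K)=\{v\mid K\text{ is a block at }v\},\qquad D_O(x)=\{v\notin\st(x)\mid\rho_x^v\in O\}.
\]
For $O=\Out^0(\AG)$, the blocks at $v$ are the components of $\Gamma\setminus\st(v)$, so $M_O(K)=M(K)$.

\begin{definition}
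A \emph{cluster} of $O$ is a pair $(K,X)$ where $X$ is a join factor of $M_O(K)\neq\emptyset$.
\end{definition}

The next lemma is a relative version of a well-known fact about shared components; compare \cite{GPR}.

\begin{lemma}\label{lem:shared}
Let $v\neq w$ be non-adjacent. Let $K$ be a block at $v$ with $w\notin K$, and $K'$ a block at $w$ with $v\notin K'$. If $K\cap K'\neq\emptyset$, then $K=K'$.
\end{lemma}
\begin{proof}
As $w\notin K\cup\st(v)$, no vertex of $K$ is adjacent to $w$. For the same reason, an invariant subgraph that meets $K$ and avoids $v$ also avoids $w$. Hence, $K$ lies in a single block at $w$, so $K\subseteq K'$. The other inclusion follows by symmetry.
\end{proof}

\begin{proposition}\label{prop:clusters}
Let $\Delta$ be invariant, with restriction map $R$. Call a cluster $(K,X)$ of $O$ \emph{inner} if $X\subseteq\Delta$ and $K\cap\Delta\neq\emptyset$, and \emph{outer} otherwise.
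\begin{enumerate}
\item The map $(K,X)\mapsto(K\cap\Delta,X)$ is a bijection from the inner clusters to the clusters of $\im R$.
\item The clusters of $\ker R$ are the outer clusters, together with one additional cluster of the form $(K,\{v\})$ for each $v\in\Delta$ with $\Delta\not\subseteq\st(v)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Form a graph $\mathfrak B(O)$ whose vertices are the pairs $(v,K)$ with $K$ a block at $v$. Join $(v,K)$ and $(w,K)$ if $v\neq w$ are non-adjacent. Its components are the clusters. Call $(v,K)$ inner if $v\in\Delta$ and $K\cap\Delta\neq\emptyset$, and outer otherwise.

If $w\notin\Delta$, then $\Delta\setminus\st(w)$ lies in a single block at $w$. Suppose that an inner pair $(v,K)$ were joined to an outer pair $(w,K)$. Then $w\notin\Delta$, so $K\supseteq\Delta\setminus\st(w)\ni v$, which is absurd. Thus, each cluster consists only of inner pairs or only of outer pairs.

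By Theorem~\ref{thm:DW}(2), the map $(v,K)\mapsto(v,K\cap\Delta)$ is a bijection from the inner pairs to the vertices of $\mathfrak B(\im R)$. It preserves edges. It also reflects them: if $v,w\in\Delta$ are non-adjacent and their blocks $K,K'$ have the same non-empty intersection with $\Delta$, then $w\notin K$ and $v\notin K'$, so $K=K'$ by Lemma~\ref{lem:shared}. This proves the first claim.

The blocks of $\ker R$ at $v$ are obtained from those of $O$ by merging all blocks that meet $\Delta$ into one block $K_v$. If $v\notin\Delta$, this changes nothing. So the vertices of $\mathfrak B(\ker R)$ are the outer pairs and the pairs $(v,K_v)$ with $v\in\Delta$ and $\Delta\not\subseteq\st(v)$. The latter are isolated. Indeed, a neighbour $(w,K_v)$ would satisfy $K_v=K_w\supseteq\Delta\setminus\st(w)\ni v$.
\end{proof}

\subsection{Clusters in the base cases}
In case (a) there are no clusters, and in case (b) the groups $O$ and $O'$ have the same clusters. The other two cases are described by the following lemmas.

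\begin{lemma}\label{lem:caseC}
In case (c), the clusters are the pairs $(P,X)$ with $P$ a part and $X$ a join factor of $\Gamma\setminus P$, together with one cluster $(X_i\setminus\st(v),\{v\})$ for each $v\in X_i$ with $X_i\not\subseteq\st(v)$. We have $D_O(x)=\Gamma\setminus\{x\}$ if $x$ is loose, and $D_O(x)=\emptyset$ otherwise.
\end{lemma}
\begin{proof}
The blocks at $v$ are the parts not containing $v$ and, if $v\in X_i$, the set $X_i\setminus\st(v)$ provided that it is non-empty. Two vertices of $X_i$ that give the same set $X_i\setminus\st(v)$ are adjacent. The statement about $D_O(x)$ is clear.
\end{proof}

\begin{lemma}\label{lem:caseD}
In case (d), the group $O$ contains no transvections, and $|X|=1$ for every cluster $(K,X)$. The rank of $O$ is the number of clusters minus $|\Gamma|$.
\end{lemma}
\begin{proof}
Suppose that $\rho_x^v\in O$. Then $O$ acts non-trivially on $\{x\}\cup\{u\mid\rho_x^u\in O\}$, so this set is all of $\Gamma$. It follows that $x$ lies in no invariant subgraph and that every $y\in\lk(x)$ has $\st(y)=\Gamma$. As $z(\Gamma)=0$, the vertex $x$ is isolated. This contradicts (d). So $O$ is generated by the $\pi_K^v$ with $K$ a block at $v$.

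Suppose that $v,w\in M_O(K)$ are non-adjacent and let $x\in K$. The commutator of $\pi_K^v$ and $\pi_K^w$ fixes $v$ and $w$ and conjugates $x$ by a commutator of $v$ and $w$. Retracting onto the free group on $v,w,x$ shows that it is not inner. As $O$ is abelian, every $M_O(K)$ is therefore complete.

For each $v$, the product of the $\pi_K^v$ over all blocks at $v$ is inner. There are no further relations in the abelian group $O$. Indeed, if an automorphism sends each generator $x$ to $g_xxg_x^{-1}$, then the exponent sum of $v$ in $g_x$ is well-defined for $x\notin\st(v)$. These sums give a homomorphism $O\to\bigoplus_v\Z^{\Gamma\setminus\st(v)}/\Z(1,\dots,1)$, which sends $\pi_K^v$ to the indicator vector of $K$ in the summand of $v$.
\end{proof}

\section{Duality and dimension for $\Out(\AG)$}\label{sec:main}

\subsection{Proof of Theorem~\ref{thmA}}
Theorem~\ref{thmA} is the case $O=\Out^0(\AG)$ of the following.

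\begin{theorem}\label{thm:relative}
A relative automorphism group $O$ of a RAAG is a virtual duality group if and only if every $M_O(K)$ is Cohen--Macaulay. The same is true over each field.
\end{theorem}
\begin{proof}
We first work over $\F$. The condition says that $X$ is Cohen--Macaulay for every cluster $(K,X)$. By Proposition~\ref{prop:clusters}, it holds for $O$ if and only if it holds for $\ker R$ and $\im R$. By Lemma~\ref{lem:extension}, the same is true of duality. In case (b), both properties hold for $O$ if and only if they hold for $O'$. So it suffices to check the base cases.

In case (a), $O$ is a virtual duality group by \cite{BS} and there are no clusters. In case (d), $O$ is free abelian and the condition holds by Lemma~\ref{lem:caseD}. In case (c), Lemma~\ref{lem:caseC} shows that the condition holds if and only if $\Gamma\setminus P$ is Cohen--Macaulay for every part $P$. If there are two parts, this means that both are Cohen--Macaulay. If there are more, each $\Gamma\setminus P$ is disconnected, so it means that $\Gamma$ has no edges. This agrees with Theorem~\ref{thmC} if $k\geq1$, and with \cite{BF} if $k=0$.

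In all base cases, $\dim O$ does not depend on $\F$. By Lemma~\ref{lem:extension}, the same holds for every $O$. Hence, $\dim O=\vcd(O)$, and $O$ is a virtual duality group if and only if it is one over every field. Likewise, a finite complex is Cohen--Macaulay over $\Z$ if and only if it is so over every field.
\end{proof}

\subsection{An additive invariant}
Fix $f\in\{\dep,\dim\}$. We will write down a number $I_f(O)$ and show by induction that it equals $f(O)$.

Let $X$ be a graph divided into parts with no edges between them, where $m$ of the one-vertex parts are declared loose and the other parts are $X_1,\dots,X_k$. Define $e_f(X)$ by \eqref{eq:e}, and put
\[
n_f(X)=\sum_{P\text{ a part}}f(X\setminus P)+\sum_{x\text{ loose}}f(X\setminus\{x\})-m .
\]

\begin{lemma}\label{lem:arith}
\leavevmode
\begin{enumerate}
\item If $X$ has at least two parts, then $f(\Out(A_X;\{A_{X_i}\}^t))=e_f(X)-\sum_iz(X_i)$.
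\item If $X$ consists of two loose parts, then $e_f(X)=n_f(X)-1$. In all other cases with at most two parts, $e_f(X)=n_f(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $k=0$, the first claim is the value $2m-3$ from \cite{BF}. For $k\geq1$, it is Theorem~\ref{thmC}, because $\dep X=1$ and $\dim X=\max_i\dim X_i$. For the second claim, let $(k,m)$ be $(1,0)$, $(0,1)$, $(2,0)$ or $(1,1)$. Then both sides are equal to $0$, $-1$, $f(X_1)+f(X_2)$ and $2f(X_1)-1+1$, respectively. For $(k,m)=(0,2)$, we have $e_f=1$ and $n_f=2$.
\end{proof}

\begin{definition}
A \emph{system} of $O$ is a set $X\subseteq\Gamma$ with a partition into at least three parts such that, for every part $P$, there is a cluster $(K_P,X\setminus P)$ with $P\subseteq K_P$. A part $\{x\}$ is \emph{loose} if $X\setminus\{x\}\subseteq D_O(x)$.
\end{definition}

There are no edges between the parts of a system, and the blocks $K_P$ are distinct. We also need three counts:
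\begin{itemize}
\item $\tau(O)$ is the number of edges $\{x,v\}$ of $\Gamma$ with $\rho_x^v\in O$ or $\rho_v^x\in O$;
\item $\kappa(O)$ is the number of pairs $\{x,y\}$ with $D_O(x)=\{y\}$ and $D_O(y)=\{x\}$;
\item $\displaystyle \nu_f(O)=\sum_{\text{clusters }(K,X)}f(X)+\sum_{x\in\Gamma}f(D_O(x))-(|\Gamma|-z(\Gamma))$.
\end{itemize}
Now define
\[
I_f(O)=\nu_f(O)+\tau(O)-\kappa(O)+\sum_{\text{systems }X}\bigl(e_f(X)-n_f(X)\bigr).
\]

\begin{lemma}\label{lem:additive}
If $R$ is the restriction to an invariant subgraph $\Delta$, then $I_f(O)=I_f(\ker R)+I_f(\im R)$.
\end{lemma}
\begin{proof}
Let $x\in\Delta$. Then all transvections $\rho_x^v\in O$ have $v\in\Delta$ and pass to $\im R$, and none lies in $\ker R$. If $x\notin\Delta$, they all lie in $\ker R$. Hence, $\tau$, $\kappa$ and $\sum_xf(D_O(x))$ are additive. The additional clusters of $\ker R$ in Proposition~\ref{prop:clusters} contribute $|\Delta|-z(\Delta)$. This cancels the last term of $\nu_f(\im R)$, so $\nu_f$ is additive.

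It remains to match the systems. The clusters in a system have at least two vertices in their second entry. So by Proposition~\ref{prop:clusters}, the systems of $\im R$ are the systems of $O$ all of whose clusters are inner, and those of $\ker R$ are the ones all of whose clusters are outer.

There are no mixed systems. Assume that $(K_P,X\setminus P)$ is inner, so that $X\setminus P\subseteq\Delta$. At each $v\in P$, there are two different blocks $K_{P'}$ and $K_{P''}$ that meet $\Delta$, which forces $v\in\Delta$. Hence $X\subseteq\Delta$, and all clusters of the system are inner.

Finally, the loose parts agree. This is clear for inner systems. If $\{x\}$ is a loose part and $x\in\Delta$, then $X\subseteq\Delta$ and the system is inner. So in an outer system, the loose vertices lie outside $\Delta$ and remain loose in $\ker R$.
\end{proof}

\begin{proposition}\label{prop:invariant}
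For every relative automorphism group $O$, we have $f(O)=I_f(O)$.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:extension} and~\ref{lem:additive}, we can assume that we are in one of the cases of Theorem~\ref{thm:DW}(3).

In case (a), $I_f(O)=\tau(O)=ln+\binom n2$, which is $f(O)$ by \cite{BS}. In case (b), $I_f(O)-I_f(O')=\tau(O)-\tau(O')$ is the rank of the kernel, and we conclude by induction. In case (d), $I_f(O)=\nu_f(O)$ is the rank of $O$ by Lemma~\ref{lem:caseD}.

In case (c), we have $\tau(O)=0$, and Lemma~\ref{lem:caseC} gives
\[
\nu_f(O)=n_f(\Gamma)-\sum_iz(X_i).
\]
By the same lemma, every block $K_P$ of a system is a part of $\Gamma$. So there is no system if $\Gamma$ has two parts. If it has more, each $\Gamma\setminus P$ has a single join factor, and $\Gamma$ is the only system. Also, $\kappa(O)=1$ if $\Gamma$ consists of two loose vertices, and $\kappa(O)=0$ otherwise. By Lemma~\ref{lem:arith}, we get $I_f(O)=e_f(\Gamma)-\sum_iz(X_i)=f(O)$.
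\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
We evaluate $I_f$ for $O=\Out^0(\AG)$. Here $\tau(O)=t(\Gamma)$.

Let $K$ be a block at $v$. Then $M=\lk(N(K))$ is closed and contains $v$, the set $K$ is a component of $\Gamma\setminus\lk(M)$, and $M(K)=M\setminus K$. Conversely, let $M$ be closed. A component $K$ of $\Gamma\setminus\lk(M)$ that meets $M$ has $N(K)=\lk(M)$, so $\lk(N(K))=M$. Exactly $p(M)$ further components satisfy this equation. Hence,
\[
\sum_{\text{clusters }(K,X)}f(X)=\sum_{M\text{ closed}}\Bigl(p(M)f(M)+\sum_{P\text{ a part of }M}f(M\setminus P)\Bigr).
\]
Every vertex $x$ is a loose part of exactly one closed set, namely $M=\lk(\lk(x))$, and $D_O(x)=M\setminus\{x\}$. It follows that
\begin{equation}\label{eq:nu}
\nu_f(O)=z(\Gamma)+\sum_{M\text{ closed}}\bigl(n_f(M)+p(M)f(M)\bigr).
\end{equation}
It also follows that $\kappa(O)$ counts the closed sets that consist of two loose parts.

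We claim that the systems are the closed sets with at least three parts. Such a closed set is a system, because each $M\setminus P$ is disconnected and so has a single join factor.

Conversely, let $X$ be a system. Take two parts $P,P'$ and a vertex $v$ in a third one. Every vertex of $N(K_P)$ is adjacent to $v$ and to $P'\subseteq K_{P'}$, so it lies in $N(K_{P'})$. Thus, all $N(K_P)$ are equal to one set $\Theta$. The closed set $M=\lk(\Theta)$ contains $X$. Moreover, $\Theta\subseteq\lk(M)\subseteq\lk(P)\cap\lk(v)\subseteq N(K_P)=\Theta$. So the $K_P$ are components of $\Gamma\setminus\lk(M)$, and $M(K_P)=M\setminus K_P$ is disconnected. Its only join factor is $X\setminus P$. This holds for all $P$, so $X=M$ with the same parts. The two notions of a loose part agree, as both say that $\lk(x)=\lk(M)$. This proves the claim.

By the claim and Lemma~\ref{lem:arith}(2), the last two terms in the definition of $I_f(O)$ replace every $n_f(M)$ in \eqref{eq:nu} by $e_f(M)$. Proposition~\ref{prop:invariant} now gives the formula. That $\dim O=\vcd(O)$ was shown in the proof of Theorem~\ref{thm:relative}. \qed

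\section{Examples}\label{sec:examples}

\paragraph{Triangle-free graphs}
Let $\Gamma$ be connected and triangle-free. Every block $K$ has a neighbour $u$, and $M(K)\subseteq\lk(u)$ has no edges. So $\Out(\AG)$ is a virtual duality group.

\paragraph{Trees}
Let $\Gamma$ be a tree with $E$ edges and $\ell$ leaves that is not a star. Then $t(\Gamma)=\ell$, $z(\Gamma)=0$ and all $p(M)$ vanish. The closed set $\Gamma$ contributes $0$. For each vertex $u$ that is not a leaf, the set $\lk(u)$ contributes $2|\lk(u)|-2$ and the set $\{u\}$ contributes $-1$. The total is $E+2\ell-3$, which recovers the virtual cohomological dimension found in \cite{BCV}.

\paragraph{A smallest counterexample}
If $\Gamma$ has at most three vertices, each $M(K)$ has at most two and is Cohen--Macaulay. Now let $\Gamma$ consist of an edge and two isolated vertices $x,y$, so that $\AG=\Z^2\ast F_2$. Then $M(\{x\})$ is the disjoint union of an edge and a point, and duality fails. The closed set $\Gamma$ has $k=1$ and $m=2$, with $e_{\dep}=6$ and $e_{\dim}=8$. Each endpoint of the edge is closed and contributes $-1$, and $t(\Gamma)=1$. Hence, $\dep\Out(\Z^2\ast F_2)=5$ and $\vcd\Out(\Z^2\ast F_2)=7$.

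\paragraph{Automorphism groups}
The group $\Aut(\AG)$ is an extension of $\Out(\AG)$ by $\AG/Z(\AG)$. By Lemma~\ref{lem:extension}, it is a virtual duality group if and only if $\Gamma$ and all $M(K)$ are Cohen--Macaulay.

\section{Closing comments and open questions}\label{sec:closing}

\paragraph{Boundary structures}
The coset complex of \cite{Br} is Cohen--Macaulay for every $\Gamma$, and its dimension only depends on the equivalence classes of vertices. Br\"uck points out that it does not reflect partial conjugations well. Theorem~\ref{thmA} shows that it is exactly the partial conjugations that decide duality. A boundary for a classifying space of $\Out(\AG)$ would have to see the flag complexes of the graphs $M(K)$. It would be interesting to construct one.

\paragraph{The dualising module}
We determine when a dualising module exists, but we do not describe it as a module. Our proof only gives a filtration whose pieces come from the complexes $C(F,\Omega)$, from Steinberg modules and from the dualising modules of RAAGs and of $\Out(F_n)$. Is there a description in terms of a single simplicial complex?

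\paragraph{Intermediate degrees}
We locate the lowest and the highest non-zero group $H^j(\Out(\AG);\F\Out(\AG))$, but not those in between. A first step would be to decide whether the spectral sequence in the proof of Theorem~\ref{thmC} degenerates. We also do not address simple connectivity at infinity.

\begin{thebibliography}{BMMM}
\small
\bibitem[BF]{BF} M.~Bestvina and M.~Feighn, \emph{The topology at infinity of $\Out(F_n)$}, Invent. Math. 140 (2000).
\bibitem[Bi]{Bi} R.~Bieri, \emph{Homological dimension of discrete groups}, 2nd ed., Queen Mary College Mathematics Notes, 1981.
\bibitem[BE]{BE} R.~Bieri and B.~Eckmann, \emph{Groups with homological duality generalizing Poincar\'e duality}, Invent. Math. 20 (1973).
\bibitem[BS]{BS} A.~Borel and J.-P.~Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).
\bibitem[BMMM]{BMMM} N.~Brady, J.~McCammond, J.~Meier and A.~Miller, \emph{The pure symmetric automorphisms of a free group form a duality group}, J. Algebra 246 (2001).
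\bibitem[BM]{BM} N.~Brady and J.~Meier, \emph{Connectivity at infinity for right angled Artin groups}, Trans. Amer. Math. Soc. 353 (2001).
\bibitem[Br]{Br} B.~Br\"uck, \emph{Between buildings and free factor complexes: A Cohen--Macaulay complex for Out(RAAGs)}, arXiv:1906.05606.
\bibitem[BCV]{BCV} K.-U.~Bux, R.~Charney and K.~Vogtmann, \emph{Automorphisms of two-dimensional RAAGs and partially symmetric automorphisms of free groups}, Groups Geom. Dyn. 3 (2009).
\bibitem[BSV]{BSV} K.-U.~Bux, D.~Savchuk and K.~Vogtmann, \emph{On the bordification of Outer space}, J. Lond. Math. Soc. 98 (2018).
\bibitem[CV]{CV} M.~Culler and K.~Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. 84 (1986).
\bibitem[DSW]{DSW} M.~Day, A.~Sale and R.~Wade, \emph{Calculating the virtual cohomological dimension of the automorphism group of a RAAG}, Bull. Lond. Math. Soc. 53 (2021).
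\bibitem[DW]{DW} M.~Day and R.~Wade, \emph{Relative automorphism groups of right-angled Artin groups}, J. Topol. 12 (2019).
\bibitem[GL1]{GL1} V.~Guirardel and G.~Levitt, \emph{The outer space of a free product}, Proc. Lond. Math. Soc. 94 (2007).
\bibitem[GL2]{GL2} V.~Guirardel and G.~Levitt, \emph{Deformation spaces of trees}, Groups Geom. Dyn. 1 (2007).
\bibitem[GL3]{GL3} V.~Guirardel and G.~Levitt, \emph{Splittings and automorphisms of relatively hyperbolic groups}, Groups Geom. Dyn. 9 (2015).
\bibitem[GPR]{GPR} M.~Gutierrez, A.~Piggott and K.~Ruane, \emph{On the automorphisms of a graph product of abelian groups}, Groups Geom. Dyn. 6 (2012).
\bibitem[Ha]{Ha} J.~Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).
\bibitem[Iv]{Iv} N.~Ivanov, \emph{Complexes of curves and the Teichm\"uller modular group}, Russian Math. Surveys 42 (1987).
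\bibitem[JM]{JM} C.~Jensen and J.~Meier, \emph{The cohomology of right-angled Artin groups with group ring coefficients}, Bull. Lond. Math. Soc. 37 (2005).
\bibitem[Le]{Le} G.~Levitt, \emph{Automorphisms of hyperbolic groups and graphs of groups}, Geom. Dedicata 114 (2005).
\bibitem[Lo]{Lo} L.~Lov\'asz, \emph{Submodular functions and convexity}, in: Mathematical programming: the state of the art, Springer, 1983.
\bibitem[Vo]{Vo} K.~Vogtmann, \emph{$\GL(n,\Z)$, $\Out(F_n)$ and everything in between: automorphism groups of RAAGs}, in: Groups St Andrews 2013, Cambridge Univ. Press, 2015.
\bibitem[Wa]{Wa} R.~Wade, with an appendix by B.~Br\"uck, \emph{A note on virtual duality and automorphism groups of right-angled Artin groups}, Glasg. Math. J. 65 (2023).
\bibitem[Wi]{Wi} M.~Wiedmer, \emph{Right-angled Artin groups as finite-index subgroups of their outer automorphism groups}, Bull. Lond. Math. Soc. 56 (2024).
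\end{thebibliography}
\end{document}
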